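# Conformal invariance of the Ising model on aperiodic rhombus tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ising model with equal couplings on the square-symmetric aperiodic tilings by squares and $45^\circ$ rhombi. This family depends on a slope and contains the Ammann–Beenker tiling. For every badly approximable slope, we prove that the critical model is conformally invariant if and only if the model and its dual are never magnetized simultaneously. Here conformal invariance means that crossing probabilities converge and that FK interfaces converge to SLE(16/3). We prove conformal invariance unconditionally when the first partial quotient of the slope is large compared with the others. For the Ammann–Beenker tiling itself, the non-coexistence condition remains open. The main step shows that three approximate mirror symmetries force the canonical s-embeddings of periodic approximants to become flat.

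## 1. Introduction, main results and perspectives

### 1.1. General context

The critical planar Ising model is conformally invariant on isoradial graphs with Z-invariant weights [CS]. By Chelkak's theory of s-embeddings, the same holds on all doubly periodic graphs [Ch]. Quasicrystals are the next natural class of graphs. Luck's criterion [Lu] and simulations, such as [LLT] for the Ammann–Beenker tiling, predict the same critical behavior there. Z-invariant weights on such tilings are exactly solvable [AP], but no solution is known for equal couplings.

Results on general s-embeddings [Ch, Ma1, Pa, CW] start from an embedding with controlled geometry. For a given aperiodic graph, neither such an embedding nor the critical temperature is known in advance. The closest results of which we are aware concern small perturbations of the couplings on $\mathbb Z^2$. Gallone and Mastropietro [GM] obtain the energy correlations for weak analytic quasi-periodic modulations. Weak random bonds are treated in [Ma2, OA].

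In this paper the aperiodicity lies in the graph. A tiling differs from its periodic approximants by changes of order one along entire lines, and line defects are marginal perturbations of the Ising model. We show that their effect nevertheless vanishes.

### 1.2. The tilings

For $\alpha\in(0,1)$ and $\gamma\in(\mathbb R/\mathbb Z)^2$, consider the four families of lines
$$x\in\mathbb Z,\qquad y\in\mathbb Z,\qquad \alpha(x+y)+\gamma_1\in\mathbb Z,\qquad \alpha(x-y)+\gamma_2\in\mathbb Z. \tag{1.1}$$
If no three lines meet, let $G(\alpha,\gamma)$ be the adjacency graph of the faces of this arrangement. By de Bruijn's construction [dB, Be], it is the edge graph of a tiling by squares and $45^\circ$ rhombi. We draw the tiling with edge length $(1+\sqrt2\alpha)^{-1}$, so that each vertex lies within $O(1)$ of its face.

Let $\mathcal G_\alpha$ consist of these graphs and their local limits. The value $\alpha=1/\sqrt2$ gives the Ammann–Beenker tilings.

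We consider the Ising model on $G\in\mathcal G_\alpha$ with coupling $1$ on every edge, at inverse temperature $\beta$. It is *magnetized* if $\mathbb E^+[\sigma_v]>0$.

### 1.3. Main results

Let $D$ be a discrete topological rectangle with wired arcs $A,B$ and two free arcs. Each wired arc is merged into a single spin, and we set $P(D)=\mathbb E[\sigma_A\sigma_B]$. This is the FK probability that $A$ and $B$ are connected.

A continuous topological rectangle has *modulus* $\kappa\in(0,1)$ if it is conformally equivalent to $\mathbb H$ with $A=[-1,1]$ and $B=\{|x|\ge1/\kappa\}$.

We say that $\alpha$ is *in the Ising class* if there is $\beta_c$ such that the following hold for every $G\in\mathcal G_\alpha$.

* **(a)** The model is magnetized if and only if $\beta>\beta_c$.
* **(b)** At $\beta_c$, if uniformly bounded topological rectangles $D^\delta$ on $\delta G$ converge in the Carathéodory sense to one of modulus $\kappa$, then $P(D^\delta)\to\sqrt\kappa$.
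* **(c)** At $\beta_c$, if uniformly bounded Dobrushin domains on $\delta G$ converge in the Carathéodory sense, then the FK interface, mapped conformally to $(\mathbb H;0,\infty)$, converges in law to SLE(16/3).

The limit in (b) is the one found in [CS] for the square lattice.

**Theorem 1.1.** *For every $K$ there is $a_0$ such that every irrational $\alpha=[0;a_1,a_2,\dots]$ with $a_1\ge a_0$ and $a_j\le K$ for $j\ge2$ is in the Ising class.*

For example, this covers $\alpha=1/(a+\sqrt2)$ for all large integers $a$.

**Theorem 1.2.** *A badly approximable $\alpha$, in particular $\alpha=1/\sqrt2$, is in the Ising class if and only if there are no $G\in\mathcal G_\alpha$ and $\beta$ for which the model and its Kramers–Wannier dual are both magnetized.*

Both theorems follow from a finite-size criterion. Merge all spins in the ball $B(x,r)$, and all spins outside $B(x,R)$. Let $P(x;r,R)$ be the correlation of the two resulting spins, and let $P^*(x;r,R)$ be the same quantity for the dual model. Put
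$$\mu(\alpha)=\inf_R\ \sup_{G\in\mathcal G_\alpha,\ \beta,\ x}\ \min\{P,P^*\}(x;10,R).$$

**Theorem 1.3.** *For every $K$ there is $\varepsilon(K)>0$ with the following property. If $\alpha$ is irrational, $a_j\le K$ for $j\ge2$, and $\mu(\alpha)\le\varepsilon(K)$, then $\alpha$ is in the Ising class.*

### 1.4. Further perspectives

We do **not** prove non-coexistence for the Ammann–Beenker tiling, so for that tiling our result is only a reduction. The condition has to hold for all members of $\mathcal G_\alpha$, including the singular ones, which ergodic arguments do not reach. By Theorem 1.3, a finite-volume estimate would suffice.

Penrose tilings are not covered, because their periodic approximants have too few approximate mirrors.

### 1.5. Organization of the paper

Section 2 recalls the formalism of [Ch] and proves two comparison estimates. Section 3 derives the crossing formula on asymptotically flat s-embeddings, without the assumptions Unif or Exp-Fat of [Ch]. Section 4 contains the main step: once the mesh of the s-embedding of a periodic approximant is small, the embedding is close to the tiling itself. In Section 5 we find one temperature that works on all scales and prove the theorems.

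## 2. Definitions and preliminaries

### 2.1. Solutions, the function $H$, and s-embeddings

We follow [Ch, Section 2]. Spins sit on *white* vertices $v^\circ$, and dual vertices $v^\bullet$ are *black*. Together they form a graph $\Lambda$. Its faces $z\in\diamondsuit$ are called *quads* and its edges $c$ are called *corners*. A quad with coupling $J$ has parameter $\theta_z=2\arctan e^{-2\beta J}$.

A *solution* is a real spinor $X$ on the corners, branching around every vertex and every quad, such that
$$X(c)=X(c')\cos\theta_z+X(c'')\sin\theta_z. \tag{2.1}$$
Here $c'$ and $c''$ are the neighbors of $c$ in $z$ that share its black and its white vertex, respectively.

A solution defines a function $H_X$ on $\Lambda\cup\diamondsuit$, up to a constant, by
$$H_X(v^\bullet)-H_X(v^\circ)=X(c)^2,$$
$$H_X(v^\bullet)-H_X(z)=X(c)X(c')\cos\theta_z,\qquad H_X(z)-H_X(v^\circ)=X(c)X(c'')\sin\theta_z .$$
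One has $H_X(z)=b\sin^2\theta_z+w\cos^2\theta_z$, where $b\ge w$ are the means of $H_X$ over the black and the white vertices of $z$. Duality exchanges the colors and replaces $H_X$ by $-H_X$.

We say that $X$ *changes sign at* $(v,z)$ if its values at the two corners of $z$ at $v$ have a negative product. If $X$ has no zeros, it changes sign exactly once in each quad, by (2.1). It changes sign at least once around each vertex, by branching.

A complex solution $\mathcal X$ defines an s-embedding $\mathcal S$ and a function $\mathcal Q$, with increments $\mathcal X(c)^2$ and $|\mathcal X(c)|^2$ from white to black. The embedding is *proper* if the images of the quads do not overlap. Its *mesh* is $\sup|\mathcal X|^2$. For each $\varphi$, the function
$$H_\varphi=\mathcal Q+\operatorname{Re}(e^{-i\varphi}\mathcal S)$$
is of the form $H_X$. We use two facts.

* A doubly periodic graph at its critical temperature has a proper s-embedding onto the plane with $\mathcal Q$ periodic and $\mathcal S$ periodic up to translations [Ch, Lemma 2.3], [KLRR]. We call it *canonical*.
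* For a proper embedding onto the plane, $|\mathcal Q(v)-\mathcal Q(v')|\le|\mathcal S(v)-\mathcal S(v')|$ [Ch, Section 2.3].

### 2.2. A comparison principle

We regard a quad as adjacent to its four vertices. For equal parameters, the next lemma and its proof are due to Park [Ch, Proposition 2.11].

**Lemma 2.1.** *Let $U\subset\Lambda\cup\diamondsuit$ be finite, with outer boundary $\partial U$. Let $X,Z$ be solutions near $U$ for parameters $\theta^X\le\theta^Z$. Then the maximum of $H_X-H_Z$ over $U\cup\partial U$ is attained on $\partial U$.*

*Proof.* Write $d=H_X-H_Z$. By the averaging formula, $d(z)$ is at most a strict convex combination of the values of $d$ at the vertices of $z$.

Suppose that $d$ is maximal at a white vertex $v\in U$, and that $X^2\ne Z^2$ at all corners at $v$. Then $|Z|>|X|$ at these corners. The spinor $Z$ changes sign at some $(v,z)$. Since $\sin\theta_z^Z\ge\sin\theta_z^X$, this gives $d(z)>d(v)$, a contradiction. At a black vertex we have $|X|>|Z|$, and we use a sign change of $X$ together with $\cos\theta^X\ge\cos\theta^Z$.

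By continuity, we may multiply $Z$ by a generic factor close to $1$. Then $X(c)^2=Z(c)^2$ only if both values vanish. So a maximizing vertex in $U$ has a corner at which both vanish. The quads at this corner are then maximizers, and so are their vertices. Repeating this, the maximum spreads to $\partial U$. ∎

Call a function $u$ *super* on a region if, for every finite $U$ in it and every solution $Z$, the minimum of $u-H_Z$ over $U\cup\partial U$ is attained on $\partial U$. Define *sub* symmetrically. Each $H_X$ is both super and sub. If $X$ is a solution for larger couplings, $H_X$ is still sub.

We also need a **pasting rule**. If $u$ is super on a region and $u\ge g$ on its boundary, then $\min(u,g)$, extended by the constant $g$, is super. Indeed, the minimum in the definition is attained either on $\partial U$ or at a point where the new function equals $g$. In the second case $H_Z$ is maximal at that point. It is then also maximal at a point of $\partial U$, and the minimum is attained there too.

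### 2.3. Domains and observables

Discrete domains are bounded by half-quads, as in [Ch]. A Kadanoff–Ceva observable solves (2.1) in the domain, with $\theta=0$ on wired half-quads and $\theta=\pi/2$ on free ones. Its function $H$ is constant on each boundary arc.

Giving a half-quad its true parameter instead raises $H$ at its center on a wired arc, and lowers it on a free arc. We do this on wired arcs when bounding $H$ from below, and on free arcs when bounding it from above. By Lemma 2.1, $H$ is then super in the first case and sub in the second, with the required inequality on the boundary.

Given a topological rectangle $D$, merge its free arcs into one black vertex $f$, and set $Z_D(c)=\mathbb E[\chi_c\mu_f\sigma_B]$. At the ends of $B$ this observable equals $\pm1$, and at the ends of $A$ it equals $\pm P(D)$. Hence
$$H_{Z_D}=0\ \text{ on the free arcs},\qquad H_{Z_D}=-1\ \text{ on }B,\qquad H_{Z_D}=-P(D)^2\ \text{ on }A. \tag{2.2}$$
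The observable branches at every vertex except $f$ and $B$, and in particular at $A$. So Lemma 2.1 gives $-1\le H_{Z_D}\le0$, and
$$A\text{ is joined to }B\text{ by a path on which }H_{Z_D}\le-P(D)^2. \tag{2.3}$$

### 2.4. Decay of oscillations

**Lemma 2.2.** *Let $X$ be a limit of solutions without zeros on $B(x,R+5)$. Then*
$$\operatorname{osc}_{B(x,r-5)}H_X\le\big(\min\{P,P^*\}(x;r,R)\big)^2\,\operatorname{osc}_{B(x,R+5)}H_X .$$

*Proof.* We may assume that $X$ has no zeros. Let $M$ be the oscillation on the right. Let $A\subset B(x,r)$ be a connected set of white vertices containing all those in $B(x,r-3)$. Let $b$ maximize $H_X$ among the black neighbors of $A$.

At a sign change $(b,z)$, the function $H_X$ strictly increases from $b$ to $z$, and from $z$ to the opposite black vertex. Iterating gives a path $\Gamma$ from $b$ to the boundary of $B(x,R)$ on which $H_X\ge H_X(b)$. By the choice of $b$, it crosses no edge incident to $A$.

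Delete the edges crossed by $\Gamma$, merge the spins outside $B(x,R)$, and raise the couplings inside $A$ to a large value $J$. Let $Z=\mathbb E[\chi\,\mu_\Gamma\sigma_{\rm out}]$, so that $H_Z=0$ on $\Gamma$ and $H_Z=-1$ outside. Lemma 2.1 gives
$$H_X\ge H_X(b)+M H_Z .$$
As $J\to\infty$, the values of $H_Z$ on $A$ tend to $-\mathbb E[\sigma_A\sigma_{\rm out}]^2$. By Griffiths' inequality this is at least $-P(x;r,R)^2$. This proves the bound with $P$, and duality gives the bound with $P^*$. ∎

## 3. Convergence on flat s-embeddings

A sequence of weighted graphs drawn in the plane is *flat* in an open set $O$ if the graphs have proper s-embeddings with $\mathcal S_n\to\mathrm{id}$ and $\mathcal Q_n\to0$, locally uniformly in $O$. We fix such a sequence throughout this section.

### 3.1. Polynomial barriers

**Proposition 3.1.** *For all $a,b\in\mathbb C$ and every disc compactly contained in $O$, there are solutions $Z_n$ on this disc with*
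$$H_{Z_n}\to\tfrac12\operatorname{Im}\int(az+b)^2\,dz$$
*uniformly.*

*Proof.* We use the following facts from [Ch, Sections 2.3–2.7] and [CLR].

1. After a small generic rotation, $\mathcal T_n=\mathcal S_n-i\mathcal Q_n$ maps the quads to a tiling by non-convex quadrilaterals. Each vertex is the reflex vertex of exactly one of them. Solutions correspond to s-holomorphic functions $F$. These are exactly the gradients, $du=\operatorname{Re}(F\,d\mathcal T_n)$, of continuous real functions $u$ that are affine on each quadrilateral.
2. If $\mathcal Q_n\to0$, uniformly bounded s-holomorphic functions are locally uniformly precompact. Each limit $f$ is holomorphic, and the functions $H$ converge to $\frac12\operatorname{Im}\int f^2dz$. This is [Ch, Theorem 2.17 and Proposition 2.21], where Exp-Fat serves only to obtain the uniform bound.

Constants are s-holomorphic. So it suffices to find uniformly bounded $F_n\to az$. We use a discrete form of Radó's gradient estimate for saddle surfaces.

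Take a slightly larger disc in the $\mathcal T_n$-plane. Join each vertex in it to the other three vertices of the quadrilateral in which it is reflex, and cut these segments at the circle. The vertex is a strict convex combination of the three endpoints. This defines a martingale random walk stopped on the circle.

Let $u_n$ be harmonic for this walk, with boundary values $\phi=\frac12\operatorname{Re}(az^2)$. It is affine on each quadrilateral inside the disc. Complete our planar graph to a triangulation of an inscribed polygon, adding points of the circle if needed, and extend $u_n$ affinely to the triangles.

Choose $t>0$ so small that, for every unit vector $e$, the map $z\mapsto z+te\,\phi(z)$ sends the circle homeomorphically to a strictly convex curve, preserving orientation. The Tutte–Floater theorem [Fl] says that a piecewise affine map with such boundary values is injective, provided each interior vertex is sent to a strict convex combination of the images of all its neighbors.

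Add a small weight to all edges of the triangulation, apply this theorem, and let the weight tend to zero. We find that $z+te\,u_n(z)$ has nonnegative Jacobian, that is, $1+t\,\partial_eu_n\ge0$. As $e$ is arbitrary, $|\nabla u_n|\le1/t$.

By fact 2, every limit of $u_n$ is harmonic. It is Lipschitz and equals $\phi$ on the circle, so it equals $\phi$. Hence $F_n\to az$. ∎

### 3.2. Limits of super functions

For uniformly bounded $u_n$, let $\underline u(z)$ be the lower limit of $u_n(v)$ as $n\to\infty$ and $v\to z$. We use such limits as in the viscosity method of [BS].

**Lemma 3.2.** *(i) If the $u_n$ are super, then $\underline u$ is superharmonic.*

*(ii) Let $x_n\to x$ with $B(x,s)\Subset O$. Suppose that $u_n\ge g-1$ is super on a subregion of $B(x,s)$ containing $x_n$, and that $u_n\ge g$ on the part of its boundary inside the ball. Suppose that the complement of the subregion contains a path from $B(x,d)$ to $\partial B(x,s)$. Then $\liminf u_n(x_n)\ge g-C(d/s)^c$, with absolute constants $C,c>0$.*

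*Proof.* (i) Suppose that $\underline u-\phi$ has a local minimum at $z_0$, where $\phi$ is smooth, $\nabla\phi(z_0)\ne0$ and $\Delta\phi(z_0)>0$. Some polynomial $h$ from Proposition 3.1 has the same gradient and trace-free Hessian at $z_0$ as $\phi$. Then $\underline u-h$ has a strict local minimum at $z_0$. This contradicts the assumption that $u_n$ is super.

We remove the condition on the gradient as in [JLM]. If $\underline u$ is not superharmonic, there are a disc and a nonconstant harmonic polynomial $h$ such that $\underline u-h$ is positive on the circle and negative somewhere inside. Put $\phi=h+\epsilon h^2$ with $\epsilon>0$ small. For small $t\in\mathbb C$, the minimum $m(t)$ of $\underline u(z)-\phi(z+t)$ is attained at an interior point $z_t$. By the previous paragraph, $\nabla\phi(z_t+t)=0$.

Consequently $m(t')\le m(t)+C|t-t'|^2$, so $m$ is constant. Then $\phi$, and hence $h$, has a local maximum at $z_0$. This is impossible.

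(ii) By pasting, we may assume that $u_n\le g$ is super on the whole ball and equals $g$ on the path. Let $d<r<s/20$, and put $m=\inf_{B(x,20r)}\underline u$.

Take a piece $\Gamma$ of the path inside $B(x,2r)$ with diameter $\ell\ge r$. Consider the rectangle of size $\ell\times6\ell$ whose short midline is a diameter of $\Gamma$. The piece $\Gamma$ crosses this rectangle within its middle third. Replace $u_n$ by $g$ on one side of $\Gamma$.

By pasting and (i), the resulting subsequential limit is superharmonic in the rectangle. It is at least $m$, and equals $g$ on one outer third. So $\underline u\ge m+c(g-m)$ on a disc of radius $cr$ in the other outer third. As $\underline u$ is superharmonic, the same holds on $B(x,r)$ with a smaller $c$. Iterating over $r$ proves the claim. ∎

The symmetric statements hold for sub functions.

### 3.3. The crossing formula

Write $\operatorname{hm}$ for harmonic measure. We need an elementary fact about a topological rectangle of modulus $\kappa$:

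$$\text{if }a>\kappa b\ge0,\text{ then }a\operatorname{hm}_A+b\operatorname{hm}_B<a\text{ on some cross-cut joining the free arcs.} \tag{3.1}$$

Indeed, at the point $iy\in\mathbb H$ this function equals $\frac2\pi\big(a\arctan\frac1y+b\arctan\kappa y\big)$, which is less than $a$ for small $y$. Map the domain to a Euclidean rectangle. On each segment parallel to $A$, both harmonic measures are largest at the midpoint. So we can take the segment through the image of $iy$.

**Theorem 3.3.** *Let topological rectangles $D_n$, contained in a compact subset of $O$, converge in the Carathéodory sense to one of modulus $\kappa$. Then $P(D_n)\to\sqrt\kappa$.*

*Proof.* Pass to a subsequence with $P(D_n)\to P$, and put $H_n=H_{Z_{D_n}}$. By Lemma 3.2(i), the lower limit $\underline H$ is superharmonic.

Consider a point that is conformally close to an interior point of a boundary arc. It is close to the boundary, while its component in a ball of fixed radius meets no other arc. So Lemma 3.2(ii) applies with the boundary values (2.2). The minimum principle gives
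$$\underline H\ge-P^2\operatorname{hm}_A-\operatorname{hm}_B .$$

Suppose that $P^2>\kappa$. By (3.1), and by Lemma 3.2(ii) near the free arcs, $H_n>-P(D_n)^2$ on a cross-cut separating $A$ from $B$, for large $n$. This contradicts (2.3). Hence $P\le\sqrt\kappa$.

Duality replaces both $P$ and $\sqrt\kappa$ by their images under $t\mapsto(1-t)/(1+t)$. The bound for the dual model therefore gives $P\ge\sqrt\kappa$. ∎

By the FKG argument of [Ch, Section 5.6], uniform bounds on $P$ and $1-P$ for rectangles give circuits. Thus, in a flat sequence, an annulus of fixed shape contains an open circuit with probability at least $c_0>0$, for large $n$ and all boundary conditions. The same holds for dual circuits. We call these the *circuit estimates*.

## 4. Periodic approximants

### 4.1. Patches and approximate mirrors

Let $\alpha$ be as in Theorem 1.3. The arrangement (1.1) has triple points exactly when $\gamma$ lies on one of the *walls*
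$$\gamma_1+\alpha n\in\mathbb Z,\qquad \gamma_2+\alpha n\in\mathbb Z,\qquad \gamma_1\pm\gamma_2+2\alpha n\in\mathbb Z\qquad(n\in\mathbb Z).$$
The triple points then lie on the line $x+y=n$, $x-y=n$, $x=n$ or $y=n$, respectively. Crossing a wall changes the tiling only within $O(1)$ of that line.

The patch in $B(0,R)$ is determined by the cell containing $\gamma$ among the walls with $|n|=O(R)$. For large $R$ and $0<|n|=O(R)$, we have $\operatorname{dist}(n\alpha,\mathbb Z)\ge c(K)/R$. So every cell contains a disc of radius $c(K)/R$. Translation by $(m,n)$ shifts $\gamma$ by $\alpha(m+n,m-n)$. This gives *linear repetitivity*: each patch of radius $R$ occurs within distance $CR$ of every point.

Let $p/q=p_k/q_k$ be a convergent of $\alpha$ with $q$ odd. At least every second convergent has this property. Define
$$G_k=G\big(\tfrac pq,\ (\tfrac1{2q},\tfrac1{4q})\big).$$
This graph is $q\mathbb Z^2$-periodic. Let $\beta_k$ be its critical inverse temperature.

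Replacing $\alpha$ by $p/q$ moves the above walls by $O(R/q^2)$, and the orbit of $\gamma$ becomes $\gamma+q^{-1}\mathbb Z^2$. Hence, for some $c_1=c_1(K)>0$ and all large $k$,
$$G_k\text{ and the members of }\mathcal G_\alpha\text{ have the same patches of radius }2c_1q. \tag{4.1}$$

For the slope $p/q$, the point $u=q\gamma=(\frac12,\frac14)$ lies in the triangular cell bounded by the walls $u_2=0$, $u_1=u_2$ and $u_1+u_2=1$. Choose $0\le n<q$ with $2pn\equiv-1\pmod q$. Substituting in (1.1) shows that the reflections
$$(x,y)\mapsto(y,x),\qquad (x,y)\mapsto(x,-y),\qquad (x,y)\mapsto(2n-x,y) \tag{4.2}$$
act on $\gamma$ as the reflections in these three walls.

So let $\rho$ be one of the reflections (4.2), with axis $\ell_0$. Then **$\rho G_k$ coincides with $G_k$ outside an $O(1)$-neighborhood of the lines $\ell_0+q\mathbb Z^2$.**

The reflections and the periods generate a group containing the symmetries of the square and the translation by $(2n,0)$. We have $2n\equiv\pm q_{k-1}\pmod q$ and $q_{k-1}/q_k=[0;a_k,\dots,a_1]$. Therefore every limit point $\xi$ of $2n/q$ as $k\to\infty$ is irrational. In particular, words of bounded length give translations of arbitrarily small length relative to $q$.

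### 4.2. Rigidity of the canonical embedding

Normalize the canonical embedding of $G_k$ by $\operatorname{diam}\mathcal S([-3q,3q]^2)=1$.

**Proposition 4.1.** *Consider a sequence of approximants with $k\to\infty$ and $K$ fixed; the slope $\alpha$ may vary. If the mesh tends to zero, then the graphs $q^{-1}G_k$ at $\beta_k$ form a flat sequence in $\mathbb C$.*

*Proof.* We pass to subsequences freely. We extend $\mathcal S$ and $\mathcal Q$ to the plane by interpolation. They change by $o(1)$ under displacements of size $O(1)$.

**Step 1. The reflections almost preserve $\mathcal Q$.** Fix $\rho$ from (4.2). Let $\ell_1$ be the next line of $\ell_0+q\mathbb Z^2$ after $\ell_0$, and let $\Sigma$ be the strip between them. On $\ell_1$, the reflection $\rho$ acts as the translation by $-\nu$, where $\nu$ is a period perpendicular to $\ell_0$. Rotate $\mathcal S$ so that $\mathcal S(\cdot+\nu)=\mathcal S+ih$ with $h\ge0$.

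The function $H_\varphi\circ\rho$ comes from a solution on $\rho G_k$. Inside $\Sigma$, away from its boundary, this is also a solution on $G_k$. The difference $H_\varphi-H_\varphi\circ\rho$ is periodic along $\Sigma$. It equals $o(1)$ near $\ell_0$ and $h\sin\varphi+o(1)$ near $\ell_1$.

Lemma 2.1 applies on the cylinder obtained from $\Sigma$. The only change in its proof concerns the generic perturbation of $Z$, which must preserve the increment of $H_Z$ around the cylinder. The periodic solutions with a given increment form a hyperbola or a pair of lines. On either, no $Z(c)^2$ is locally constant unless it vanishes. So the perturbation can be made within this set.

Thus the difference lies between its two boundary values throughout $\Sigma$, up to $o(1)$. Taking $\varphi=0,\pi,\frac\pi2$, we obtain on $\Sigma$
$$\mathcal Q\circ\rho=\mathcal Q+o(1),\qquad \mathcal S\circ\rho=\mathcal S-iw+o(1),\qquad 0\le w\le h, \tag{4.3}$$
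with $w=0$ on $\ell_0$ and $w=h$ on $\ell_1$. By symmetry and periodicity, the first identity holds on the whole plane.

**Step 2. The oscillation of $\mathcal Q$ tends to zero.** We start with a *folding observation*. Let functions $f$ be invariant up to $o(1)$ under the reflections (4.2) and the periods. Fix $t<t'$ and $d>0$. Then, eventually, the sets $\{f\le t\}$ and $\{f\ge t'\}$ cannot both contain a path of diameter $dq$.

Indeed, words of bounded length give the reflections in equally spaced vertical lines, with spacing less than $dq/10$. After a diagonal reflection if necessary, the first path crosses the strip between two consecutive such lines. Reflecting this crossing repeatedly gives a horizontal crossing of a large square on which $f\le t+o(1)$. In the same way, the second path gives a vertical crossing on which $f\ge t'-o(1)$. The two crossings meet, which is a contradiction.

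Now suppose that $\operatorname{osc}\mathcal Q\ge5c>0$. By the observation, we may assume that all components of $\{\mathcal Q\ge\max\mathcal Q-2c\}$ have diameter less than $dq$. (Otherwise we use the minimum.) By Step 1, the points with $\mathcal Q\ge\max\mathcal Q-c$ are $dq$-dense. So they meet at least $c'd^{-2}$ different components in one period.

As $\mathcal Q$ is 1-Lipschitz with respect to $\mathcal S$, the images of these components contain disjoint discs of radius $c/2$. The image of one period has area at most $\pi$. For small $d$ this is a contradiction.

Hence we may assume that $\mathcal Q\to0$ uniformly. The graphs $\mathcal S(G_k)$ then form a flat sequence, and Section 3 applies in the $\mathcal S$-plane.

**Step 3. If $\lim h>0$, then $\rho$ acts as a reflection of the $\mathcal S$-plane.** Write $h$ also for the limit. Let $E$ be the limit of the sets $\mathcal S(\partial\Sigma)$. Let $\Omega$ be the union of the components of $\mathbb C\setminus E$ that are covered by $\mathcal S(\Sigma)$.

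Let $f$ be a polynomial from Proposition 3.1, with approximating solutions $Z$. Then $H_Z\circ\rho$ comes from a solution on $\Sigma$, so it is both super and sub there. By (4.3), it equals $f(\mathcal S-iw)+o(1)$.

Fix $z_0\in E$, and choose $f(z)=\operatorname{Re}(z-z_0-1+ih/2)^3$. Then
$$f(z_0-it)=3(t-h/2)^2-1 .$$
This takes the same value at $t=0$ and $t=h$. So $H_Z\circ\rho$ is almost constant on the part of $\partial\Sigma$ that is mapped near $z_0$. By Lemma 3.2(ii), $w$ is close to $0$ or to $h$ at all points of $\Sigma$ mapped sufficiently near $z_0$. This holds uniformly in $z_0$.

The function $w$ has increments $o(1)$. So on each disc of $\Omega$ lying near $E$, it stays close to just one of these two values. Along a subsequence, these choices stabilize.

By Lemma 3.2(i) with linear $f$, the upper limit of $w$ is subharmonic in $\Omega$ and its lower limit is superharmonic. Their difference is bounded and tends to zero at $\partial\Omega$, so it vanishes. Thus $w$ converges in $\Omega$, and $f(z-iw(z))$ is harmonic for every $f$ from Proposition 3.1.

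These $f$, together with constants, span all harmonic polynomials of degree at most three. Hence both $z-iw(z)$ and its square are harmonic, so $z-iw(z)$ is holomorphic or antiholomorphic on each component. As $w$ is real, it is either constant or of the form $2\operatorname{Im}z+\text{const}$ there.

On a path across $\Sigma$ there is a point with $w=h/2+o(1)$. Its image stays away from $E$, and so determines a component of $\Omega$. On this component $w$ is not constant, and its boundary values lie in $\{0,h\}$. The component is therefore a full horizontal strip of height $h/2$.

The same argument applies to $\rho\Sigma$. The two strips and their translates by $ih\mathbb Z$ are disjoint, so their closures fill the plane. It follows that $\mathcal S(\ell_0)$ and $\mathcal S(\ell_1)$ converge to the two sides of the first strip. By Lemma 3.2(ii), the formula for $w$ also holds up to these sides. Thus
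$$\mathcal S\circ\rho=R_\rho\circ\mathcal S+o(1) \tag{4.4}$$
on sets of size $O(q)$, where $R_\rho$ is the reflection in the limit of $\mathcal S(\ell_0)$.

**Step 4. The limit is a similarity.** Let $\pi_1,\pi_2$ be the limits of the images of the periods $(q,0)$ and $(0,q)$. For each $\rho$, the limiting images of the periods along and across $\ell_0$ are orthogonal. This follows from Step 3 if $\lim h>0$, and is trivial otherwise. So $\pi_1\perp\pi_2$ and $\pi_1+\pi_2\perp\pi_1-\pi_2$. In particular $|\pi_1|=|\pi_2|$.

Suppose that both vanish. By (4.3), every $H_\varphi$ is then invariant up to $o(1)$ under the reflections and the periods, on sets of size $O(q)$. By our normalization, some $H_\varphi$ has oscillation at least $\frac12$ on $[-3q,3q]^2$. The maximum principle gives long paths with high values and long paths with low values. This contradicts the folding observation.

After a similarity, we therefore have $\pi_1=1$ and $\pi_2=i$, and (4.4) holds for all three reflections. The translation by $(2n,0)$ acts in the limit as a horizontal translation, by $\xi'$ say. For integers $a,b$, the mirror line $x=(aq+2bn)/2$ is mapped to the vertical line $\operatorname{Re}z=(a+b\xi')/2+\text{const}$.

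Since $\mathcal S$ is injective, these lines keep their order. As $\xi$ is irrational, this forces $\xi'=\xi$, and the lines are dense. The same holds for horizontal lines. Hence $\mathcal S(q\,\cdot)\to\mathrm{id}$, up to a constant. ∎

## 5. The critical point and proofs of the main results

In Sections 5.1–5.3 we assume the hypotheses of Theorem 1.3.

### 5.1. Flatness of the approximants

By Proposition 4.1, the circuit estimates and compactness, there are $\varepsilon_1(K)>0$ and $c_0>0$ with the following property. If $k$ is large and the mesh of the canonical embedding of $G_k$ is at most $\varepsilon_1$, then at $\beta_k$, for all $x$,
$$\max\{P,P^*\}(x;c_1q_k/10,\,c_1q_k)\le1-c_0 . \tag{5.1}$$
By Lemma 2.2 and (4.1), the mesh is at most $C\mu(\alpha)^2+o(1)$ with an absolute constant $C$. We choose $\varepsilon(K)$ so that this is less than $\varepsilon_1$. Then (5.1) holds for all large $k$ with $q_k$ odd. By (4.1), it also holds on every $G\in\mathcal G_\alpha$.

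For an arbitrary $\beta$, monotonicity preserves (5.1) for $P$ if $\beta\le\beta_k$, and for $P^*$ if $\beta\ge\beta_k$. Both quantities are submultiplicative over nested annuli, and the scales $q_k$ have bounded ratios. Hence
$$\min\{P,P^*\}(x;r,R)\le C(r/R)^c\qquad\text{for all }\beta,\ x\text{ and }10\le r\le R. \tag{5.2}$$
In particular $\mu(\alpha)=0$. So the mesh tends to zero, and Proposition 4.1 applies to the sequence $G_k$.

Let $\Delta(\beta,r)$ be the infimum of those $\delta$ for which every ball of radius $r/\delta$, in every $G\in\mathcal G_\alpha$, has a proper s-embedding at $\beta$ with $|\mathcal S-\mathrm{id}|+|\mathcal Q|\le\delta r$. Put $\beta(R)=\beta_k$, where $q_k/R\to\infty$ sufficiently slowly. Then
$$\Delta(\beta(R),R)\to0\qquad\text{as }R\to\infty. \tag{5.3}$$

### 5.2. One temperature for all scales

Fix $G\in\mathcal G_\alpha$, and topological rectangles $D_R$ approximating a square of side $R$. For a square, $\sqrt\kappa=\sqrt2-1$. Put
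$$I_R=\{\beta:\ |P(D_R)-(\sqrt2-1)|\le\eta\}.$$
This is a compact interval. By (5.3) and Theorem 3.3, it contains $\beta(R)$ for large $R$.

**Proposition 5.1.** *If $\eta>0$ is small enough, then*
$$\lim_{s\to0}\ \limsup_{R\to\infty}\ \sup_{\beta\in I_R}\Delta(\beta,sR)=0 .$$

*Proof.* We treat $\beta\ge\beta(R)$; the other case is dual. Rescale $D_R$ to the unit square, with vertical free sides $F_1,F_2$. Write $P^*$ for the dual crossing probability.

**Step 1. Two observables.** Merge the wired arcs into one spin, and put $Z_j=\mathbb E[\chi\,\sigma_{\rm out}\mu_{F_j}]$. These are the duals of the observable in (2.2). Thus $H_{Z_1}$ equals $0$ on the wired arcs, $1$ on $F_1$, and $P^{*2}$ on $F_2$. It is at least $P^{*2}$ on a path from $F_2$ to $F_1$.

The observable $Z_1$ branches at $F_2$ but not at $F_1$, and conversely for $Z_2$. So the product $Z_1Z_2=\pm P^*$ has opposite signs at the two ends of each free arc. Let $H_{12}$ be the function with increments $Z_1Z_2$, obtained from $H$ by polarization. We can normalize it to equal $0$ on both free arcs. It then equals $P^*$ on one wired arc and $-P^*$ on the other.

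Let $(\mathcal S,\mathcal Q)$ be built from $\mathcal X=Z_2+iZ_1$. We claim that the images of all quads in the bulk have the same strict orientation.

Fix a quad $z$, and consider the increments $Z_1\,\partial Z_2/\partial\theta_z$ on the edges of $\Lambda$. Their circulation vanishes around every other quad. Around $z$, differentiating (2.1) gives the determinant of $(Z_1,Z_2)$ at two opposite corners. By [Ch, (2.7)], this determinant has the sign of the oriented area of the image of $z$. The circulation along the boundary is $\pm2\,\partial P^*/\partial\theta_z$, with a sign independent of $z$. By the strict Griffiths inequality, $\partial P^*/\partial\theta_z>0$ in the bulk. This proves the claim.

**Step 2. Limits are subharmonic.** By (5.2) and Lemma 2.2, the functions $H_Z$ with $Z\in\operatorname{span}(Z_1,Z_2)$ have locally uniform subsequential limits $h_Z$ as $R\to\infty$. These limits satisfy the maximum and minimum principles.

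As $\beta\ge\beta(R)$, each $H_Z$ is sub for the flat sequence (5.3). By Lemma 3.2, $h_Z$ is subharmonic and $h_Z\le h_Z^0$, where $h^0_Z$ is the harmonic function with the limiting boundary values.

**Step 3. If $P^*\to\sqrt2-1$, then the limits are harmonic.** Suppose that $h_{Z_1}\ne h^0_{Z_1}$. Their difference is positive and superharmonic. So, for some $\epsilon>0$, it is at least $\epsilon\operatorname{hm}_{F_1}$ on the vertical midline, and hence on the half of the square next to $F_2$. On this half,
$$h_{Z_1}\le\kappa\operatorname{hm}_{F_2}+(1-\epsilon)\operatorname{hm}_{F_1}.$$
By the proof of (3.1), the right side is less than $\kappa$ on a vertical cross-cut near $F_2$. As in Theorem 3.3, this contradicts the existence of the path from $F_2$ to $F_1$.

The same argument applies to $Z_2$. So the nonnegative quadratic form $Z\mapsto h_Z^0-h_Z$ vanishes on a basis, and hence vanishes identically. The limits are therefore
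$$\mathcal S=(1-\kappa)(\operatorname{hm}_{F_2}-\operatorname{hm}_{F_1})\pm2i\sqrt\kappa\,(\operatorname{hm}_A-\operatorname{hm}_B),$$
$$\mathcal Q=(1+\kappa)(\operatorname{hm}_{F_1}+\operatorname{hm}_{F_2}).$$
At the center of the square, $d\mathcal S$ is invertible and $d\mathcal Q=0$. So, near the center, the differential of $(\mathcal S,\mathcal Q)$ parametrizes a space-like plane in $\mathbb R^{2,1}$.

**Step 4. Blow-up.** Gradients of uniformly bounded subharmonic functions are precompact in $L^1_{\rm loc}$. By Step 3 and compactness, we can fix $\eta$ so small that every limit from Step 2 has an injective, space-like differential on a set of positive measure.

Suppose that the proposition fails along $s_j\to0$. Let $\mathbf h_j$ be corresponding limits of $(\mathcal S,\mathcal Q)$. Along a subsequence, $\nabla\mathbf h_j\to\nabla\mathbf h$ in $L^1_{\rm loc}$, where $\mathbf h$ is again a limit from Step 2. By Fubini's theorem, along a further subsequence and for almost every $x$,
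$$\nabla\mathbf h_j(x+s_j\,\cdot)\to\nabla\mathbf h(x)\quad\text{in }L^1_{\rm loc}.$$
Choose such an $x$ at which the differential is injective and space-like.

After subtracting constants and passing to a subsequence, the maps $s_j^{-1}\mathbf h_j(x+s_j\,\cdot)$ converge to a linear map, uniformly on almost every horizontal and vertical segment. The maximum and minimum principles for the functions $h_Z$ make this convergence locally uniform.

Now apply a Lorentz transformation, that is, a real-linear change of $\mathcal X$. Taking a diagonal sequence, we obtain s-embeddings on the scales $s_jR_j$ with $\mathcal Q\to0$ and $\mathcal S\to L$, where $L$ is an invertible linear map. By Step 1, all quads have the same orientation. The degree of the map is $\pm1$, so these embeddings are proper on compact sets.

By Proposition 3.1, each of its polynomials composed with $L$ is a limit of functions $H$ at $\beta$. On these scales, the graphs at $\beta(R_j)$ are still flat, provided $R_j$ is chosen large enough. So these compositions are subharmonic. The family of polynomials is closed under negation, so the compositions are harmonic. This forces $L$ to be a similarity.

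By linear repetitivity, $\Delta(\beta,s_jR_j)\to0$ along our sequence. This is a contradiction. ∎

By Proposition 5.1 and Theorem 3.3, there are $s_0<1$ and $R_0$ with $I_{R/s_0}\subset I_R$ for all $R\ge R_0$. Choose
$$\beta_c\in\bigcap_{j\ge0}I_{R_0s_0^{-j}} .$$
Changing $r$ by a bounded factor changes $\Delta(\beta,r)$ by at most a bounded factor. So Proposition 5.1 gives
$$\Delta(\beta_c,r)\to0\qquad\text{as }r\to\infty. \tag{5.4}$$

### 5.3. Proof of Theorem 1.3

Property (b) follows from (5.4) and Theorem 3.3. In particular, the circuit estimates hold at $\beta_c$ on all scales; bounded scales are covered by finite energy.

*Property (a).* The circuit estimates exclude magnetization for $\beta\le\beta_c$. They also give polynomial decay of the dual one-arm probability for all $\beta\ge\beta_c$.

Let $\pi_R(\beta)$ be the probability of a dual crossing from $B(x,R)$ to $\partial B(x,2R)$, with free boundary conditions on $B(x,4R)$. The OSSS inequality for monotonic measures [DRT, Theorem 1.1] bounds the variance of an increasing event by the sum over edges of revealment times covariance. Exploring the dual clusters from a circle of random radius gives revealments at most $CR^{-c}$. Hence, locally uniformly in $\beta\ge\beta_c$,
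$$-\pi_R'\ge cR^c\,\pi_R(1-\pi_R).$$
As $\pi_R(\beta_c)\le1-c_0$, the probability $\pi_R(\beta)$ decays stretched-exponentially in $R$ for each $\beta>\beta_c$. By the Borel–Cantelli lemma, only finitely many dual circuits surround the origin. So the model is magnetized.

*Property (c).* The circuit estimates and the domain Markov property give Condition G2 of [KS], as in Section 4.1 there. Hence the interfaces are tight, and each subsequential limit is a Loewner chain $g_t$ with a continuous driving process $W_t$. Normalize so that the free arc is mapped to $\mathbb R_+$.

Fix $x>0$, and stop the curve before it leaves $B(0,x/2)$. Cut off from the domain the preimage of the half-disc of radius $\epsilon$ around $x$, and wire the cut. In the resulting topological rectangle, the crossing probability given the initial segment of the interface is a martingale. It equals $P$ of the slit domain. By (b), it is $\sqrt\epsilon\,(M_t+O(\epsilon))+o(1)$ uniformly, where
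$$M_t=\Big(\frac{g_t'(x)}{g_t(x)-W_t}\Big)^{1/2}.$$

By the monotone coupling, the modification changes the law of the stopped interface by at most the probability of an open crossing of the half-annulus with radii $\epsilon$ and $x/4$, with both half-circles wired. By (b), the limit of this probability tends to zero with $\epsilon$. So $M_t$ is a local martingale for the limiting curve.

It follows that $W$ is a semimartingale. Let $V$ be its finite-variation part. Itô's formula gives
$$\tfrac12\,(g_t(x)-W_t)\,dV_t+\tfrac38\,d\langle W\rangle_t-2\,dt=0 .$$
Using two large values of $x$, we obtain $V=0$ and $\langle W\rangle_t=\frac{16}3t$. ∎

### 5.4. Proof of Theorem 1.2

Assume non-coexistence. Consider $\min\{P,P^*\}(x;10,R)$ as a function of the graph seen from $x$ and of $\beta\in[0,\infty]$. It is continuous in $\beta$, depends only on a finite patch, and decreases to zero as $R\to\infty$. By compactness the convergence is uniform. So $\mu(\alpha)=0$, and Theorem 1.3 applies.

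Conversely, (b) gives the circuit estimates at $\beta_c$. So the model is not magnetized for $\beta\le\beta_c$, and its dual is not magnetized for $\beta\ge\beta_c$. ∎

### 5.5. Proof of Theorem 1.1

By Theorem 1.3, it suffices to show that $\mu(\alpha)\to0$ as $\alpha\to0$. Let $\beta_0=\frac12\log(1+\sqrt2)$.

First consider $\mathbb Z^2$ at $\beta_0$, with the couplings along one diagonal zigzag path changed to any fixed positive value. This is a layered model, and it has an explicit s-embedding, as in [CHM]. Arrange the quads in columns with parameters $\theta_j$, all but one equal to $\pi/4$. Realize them as trapezoids with horizontal bases, circumscribed about unit circles. Choose the left black half-angles so that $\tan\phi_{j+1}=\tan\phi_j\cot^2\theta_j$, and obtain consecutive rows by reflection. By [Ch, (2.8)], this gives the prescribed parameters.

The angles $\phi_j$ take only two values. So the embedding has bounded lengths and angles, and it is bi-Lipschitz to the lattice. For such embeddings, the circuit estimates hold on all large scales by Mahfouf's theorem [Ma1]; see also [CW, Theorem 1.1].

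Next consider the arrangement consisting of the square grid and one diagonal line. Its graph is obtained from $\mathbb Z^2$ by cutting along a zigzag path, keeping a copy of the path on each side, and joining the two copies of each vertex by a rung. We compare it with two layered models.

* Contracting the rungs gives the layered model with doubled couplings on the path. This model dominates ours.
* On one copy of the path, delete the vertices of degree three. On the other copy, the vertices of degree three are centers of edge-disjoint stars. Each star joins one vertex on the first side to two vertices on the second. By finite energy, the connections made by a star dominate those made by two sufficiently weak edges. So our model dominates a layered model with weakened couplings on the path.

Hence the circuit estimates hold at $\beta_0$ in the presence of one diagonal line.

Finally, a ball of radius $1/(4\alpha)$ meets at most one line of each diagonal family in (1.1). In each large dyadic annulus inside this ball, choose a circle that stays away from the intersection of these two lines. Cover the circle by a bounded number of overlapping small annuli, each meeting at most one of the lines. The FKG inequality gives the circuit estimates for the dyadic annulus.

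Therefore $P$ and $P^*$ at $(x;10,1/(4\alpha))$ are both at most $C\alpha^c$ when $\beta=\beta_0$. For any other $\beta$, monotonicity preserves one of the two bounds. So $\mu(\alpha)\le C\alpha^c$. ∎
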